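\documentclass[aps,prl,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\begin{document}

\title{Failure of Conformal Invariance and SLE for Pinned Domain Walls\\ in Two-Dimensional Ising Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the two-dimensional Ising spin glass with Gaussian bonds, the ground-state domain wall from a given plaquette to a free boundary has no conformally invariant scaling limit, even along a subsequence of lattice spacings. Its endpoint is not distributed by harmonic measure, so the wall is not a radial SLE$_\kappa$ for any $\kappa$. The proof shows that conformal invariance would force the Brownian intersection exponent to be at most $1$, whereas it equals $5/4$. We also prove that with fixed boundary spins the wall is not a chordal SLE$_\kappa$ for any $\kappa<4$.
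\end{abstract}

\maketitle

Conformal invariance (CI) and the stochastic Loewner evolution (SLE) \cite{Schramm} describe the interfaces of many planar critical models. Whether they extend to disordered ground states has been studied above all in the Ising spin glass $H=-\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j$, with independent standard Gaussian $J_{ij}$. Its domain walls (DWs) have energy of order $L^\theta$ and fractal dimension $d_f$, with numerical values $\theta=-0.2793(3)$ and $d_f=1.27319(9)$ \cite{KW}. Amoruso, Hartmann, Hastings and Moore \cite{AHHM} gave numerical evidence that the DWs are conformally invariant and are SLE curves with $\kappa\approx2.1$. Bernard, Le Doussal and Middleton \cite{BDM} found $\kappa=2.32\pm0.08$ for walls with free ends. Walls pinned at a boundary bond failed their SLE tests but passed their tests of CI, and they suggested looking for a more general conformally invariant description. To our knowledge, the published evidence on these questions is entirely numerical.

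In this letter we prove that CI does not hold for spin-glass DWs in general. We first state a consequence of CI for a wall with one end pinned in the bulk and the other free. We then represent the wall by a local exploration process and show that this consequence is false. Finally we turn to SLE and to the proposed relation between $d_f$ and $\theta$.

By a \emph{polygon} we mean a bounded simply connected open set $\Omega$ whose boundary consists of finitely many horizontal and vertical segments with dyadic rational endpoints. Slits are allowed. Take $\delta=2^{-k}$ so small that $\partial\Omega$ lies on the grid $\delta\mathbb Z^2$. There is a spin in each grid cell of $\Omega$ and a bond across each grid edge inside $\Omega$. Thus the boundary is free, and the plaquettes are the grid points of $\Omega$.

Given a dyadic point $z\in\Omega$, reverse the bonds crossed by a grid path from $z$ to $\partial\Omega$. This changes periodic to antiperiodic conditions around $z$, as in the annulus of Ref.~\cite{AHHM}, with the hole reduced to one plaquette. The DW consists of the grid edges whose bond is satisfied in exactly one of the two ground states. It is a simple path from $z$ to a random point $X\in\partial\Omega$. We write $\PP^\delta_{\Omega,z}$ for its law.

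A conformally invariant limit is unchanged by the conformal automorphisms of $\Omega$ that fix $z$. Mapped to the unit disc these are rotations, so the limiting endpoint must follow the harmonic measure $\omega_\Omega(z,\cdot)$. CI therefore requires
\begin{equation}\label{CI}
\PP^\delta_{\Omega,z}(X\in I)\longrightarrow\omega_\Omega(z,I)
\end{equation}
whenever $I\subset\partial\Omega$ is a finite union of intervals.

\medskip\noindent
\textbf{Theorem 1.} \emph{There are $\eta>0$ and finitely many triples $(\Omega_j,z_j,I_j)$ such that, for every sufficiently small $\delta$,}
\[
\max_j\big|\PP^\delta_{\Omega_j,z_j}(X\in I_j)-\omega_{\Omega_j}(z_j,I_j)\big|\ge\eta .
\]
\emph{Hence there is no sequence $\delta\to0$ along which the DWs have a conformally invariant limit in all polygons.}
\medskip

The idea is to compare walls from two points at distance $\epsilon$. Each is generated by an exploration, and explorations that meet have the same endpoint. Under (\ref{CI}) the endpoints must differ with probability at least $c\epsilon$. But (\ref{CI}) also makes the explorations look Brownian from outside, and then they avoid each other with probability at most $\epsilon^{5/4+o(1)}$.

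\medskip
{\it Constructing the Arborescence---}
Let $\Phi(t)=\PP(|J|>t)$ for $t\ge0$. Then $\Phi''\ge0$. Also $\log\Phi$ is concave and vanishes at $0$, so
\begin{equation}\label{sub}
\Phi(s+t)\le\Phi(s)\Phi(t).
\end{equation}
On a finite connected loopless multigraph $G$ with $n$ vertices and $m$ edges, consider two models. Each assigns a configuration $F_v$, of weight $U_v$, to every vertex $v$, and a path $P_{ab}$ to every pair of vertices.

(J) The edges have independent weights with tail $\Phi$, and $T$ is an independent uniformly chosen vertex set of odd size. $F_v$ is the lightest edge set whose odd-degree vertices form $T\triangle\{v\}$, and $P_{ab}=F_a\triangle F_b$. This is a simple path, since switching a cycle in it would make $F_a$ or $F_b$ lighter.

(A) Independently for each edge, its two orientations (arcs) get weights with joint density $\Phi''(s+t)$, $s,t>0$. They exceed $s$ and $t$ respectively with probability $\Phi(s+t)$. $F_v$ is the lightest spanning tree directed towards $v$, called the minimal arborescence, and $P_{ab}$ is the branch of $F_b$ from $a$ to $b$.

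Take for $G$ the grid in $\Omega$, with all boundary points identified to one vertex $\partial$. The unsatisfied bonds of a spin configuration form an edge set whose odd-degree vertices are the frustrated faces, and every such set arises \cite{Barahona}. The energy is a constant plus twice the $|J|$-weight of this set. The frustrated faces form a uniform even set independent of the $|J_{ij}|$, and the reversal of bonds toggles $z$ and $\partial$. So the DW is $P_{z\partial}$ in model (J).

\medskip\noindent
\textbf{Lemma 1.} \emph{$P_{ab}$ has the same law in (J) and (A).}
\medskip

\emph{Proof.} First replace $\Phi$ on each edge $e$ by $e^{-\alpha_et}$, with $\alpha_e>0$. In (A) the two arcs are then independent. For imaginary $\beta_v$ with $\sum_v\beta_v=0$, and a path $\gamma$ from $a$ to $b$ (trivial if $a=b$), put
\[
\Psi_G(\beta;\gamma)=\mathbb E\big[e^{-\sum_v\beta_vU_v}\,\mathbf 1\{P_{ab}=\gamma\}\big].
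\]
We show that $\Psi^J_G=\Psi^A_G$ by induction on $m$. The case $m=0$ is trivial.

(i) \emph{Cells.} In (J), fix $T$. A \emph{cell} is a full-dimensional closed cone of weight vectors on which a given family $(F_v)_v$ is optimal. For a nonempty proper vertex set $S$, let $c_S$ be the indicator vector of the edges, or in (A) the arcs, that leave $S$. Call $S$ \emph{tight} for the cell if
\[
c_S(F_v)=\mathbf 1\{v\notin S\}\quad\text{for all }v .
\]
In (J) a tight set has $|S\cap T|$ odd. A tight set is connected. Otherwise split it into two parts with no edge between them, the first being $T$-odd in (J). For $v$ in the second part, $F_v$ must leave the first part, and hence $S$.

We claim that the cell is generated by the $c_S$ with $S$ tight, together with the unit vectors of the edges (arcs) lying in no $F_v$. These vectors belong to the cell, because every competitor of $F_v$ has $c_S$-weight at least $\mathbf 1\{v\notin S\}$.

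For the converse we use two min--max theorems. For weights $w\ge0$, the least weight of an edge set with odd-degree vertices $T'$ is the maximum of $\sum_Sy_S$ over $y\ge0$ supported on $T'$-odd sets with $\sum_Sy_Sc_S\le w$ \cite{EJ}. The same holds for arborescences towards a root $o$, with $y$ supported on nonempty sets not containing $o$ \cite{Fulkerson}.

Given $w$ in the cell, add a vertex $o$, joined from each $v$ by an edge (arc) of weight $M-U_v$. In (J) take $T'=T\cup\{o\}$ and represent each cut by the side not containing $o$. For large $M$ an optimum uses exactly one new edge, so every $F_v\cup\{vo\}$ is optimal. By complementary slackness, each $S$ with $y_S>0$ is left exactly once by each $F_v\cup\{vo\}$. So $S$ is tight or is the whole vertex set of $G$. Moreover $w-\sum_Sy_Sc_S$ vanishes on every $F_v$. This proves the claim. (Packings optimal for all $v$ at once go back to Seb\H{o} \cite{Sebo}.)

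(ii) \emph{Poles.} On a cell, $L(w)=\langle\alpha,w\rangle+\sum_v\beta_vU_v$ is linear. It takes the value $\alpha_e$ on a unit generator, and the value
\[
\ell_S=\sum_{e\text{ leaving }S}\alpha_e-\sum_{v\in S}\beta_v
\]
on a tight $c_S$. The integral of $e^{-L}$ over a simplicial cone is the absolute determinant of its generators divided by the product of their $L$-values. Triangulate each cell using the generators from (i). The denominators $\alpha_e$ cancel against the normalization of the exponential densities, and distinct $S$ give non-proportional forms $\ell_S$. So $\Psi_G$ is a rational function of $(\alpha,\beta)$, homogeneous of degree zero. Its only possible poles are simple and lie on the hyperplanes $\ell_S=0$ with $S$ connected.

(iii) \emph{Residues.} Let $S$ be connected with $2\le|S|<n$. Let $G[S]$ be the induced graph, and let $G/S$ be the graph with $S$ contracted to a vertex $*$ and loops removed. When $S$ is tight, $P_{ab}$ meets $S$ in at most one stretch. So if $\gamma$ meets $S$ in several stretches, the residue at $\ell_S=0$ vanishes in both models.

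Otherwise let $\gamma'$ be the stretch (a trivial path if there is none), and let $\gamma''$ be the image of $\gamma$ in $G/S$. We claim that in both models
\begin{equation}\label{res}
\Res_{\ell_S=0}\Psi_G(\beta;\gamma)
=\Psi_{G[S]}(\beta';\gamma')\Res_{\ell_{\{*\}}=0}\Psi_{G/S}(\beta'';\gamma'').
\end{equation}
Here $\beta'_x$ is $\beta_x$ minus the total rate of the edges leaving $S$ at $x$, so that $\sum_{x\in S}\beta'_x=-\ell_S=0$. Also $\beta''_*=\sum_{x\in S}\beta_x$, and $\beta''=\beta$ off $S$.

Take a cell $C$ for which $S$ is tight, and triangulate it so that $c_S$ is a generator of every simplicial cone. Its contribution to the residue is the integral of $e^{-L}$ over $(C+\RR c_S)/\RR c_S$, evaluated by the simplicial formula. This rational function does not depend on the triangulation and is multiplicative over products of cones \cite{Barvinok}.

Now $w\in C+\RR c_S$ means that $w+tc_S\in C$ for all large $t$. Then each $F_v$ is the lightest configuration that leaves $S$ exactly $\mathbf 1\{v\notin S\}$ times, and it splits into an inner and an outer part:
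\begin{itemize}
\item for $v\in S$, into $F'_v$ on $G[S]$ and $F''_*$ on $G/S$;
\item for $v\notin S$, into $F''_v$, which leaves $S$ once at some $x\in S$, and $F'_x$.
\end{itemize}
The inner family is optimal for the restriction $w'$ of $w$ to $G[S]$. The outer family is optimal, subject to the same constraint, for the weights $w''$ obtained by adding $U'_x$ to each edge (arc) leaving $S$ at $x$. Conversely, such inner and outer families combine into a family that is optimal at $w+tc_S$ for large $t$.

Thus the cones $C+\RR c_S$ correspond bijectively to the products $C'\times(C''+\RR c_{\{*\}})$, where $C'$ is a cell of $G[S]$ and $C''$ is a cell of $G/S$ for which $\{*\}$ is tight. On each cone the map $w\mapsto(w',w'')$ is linear with determinant one, and it sends $c_S$ to $(0,c_{\{*\}})$. In (J), $T$ corresponds to the odd sets $T\cap S$ and $(T\setminus S)\cup\{*\}$, and their uniform probabilities multiply.

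We have $U_v=U''_v$ off $S$ and $U_x=U'_x+U''_*$ on $S$. Hence $L$ is the sum of the inner and outer linear forms with parameters $\beta'$ and $\beta''$. Finally, $P_{ab}=\gamma$ exactly when the outer path is $\gamma''$ and the inner path between the ends of $\gamma'$ is $\gamma'$. This proves (\ref{res}).

(iv) \emph{The numerator.} Both graphs on the right of (\ref{res}) have fewer edges than $G$. By induction, $\Psi^J_G-\Psi^A_G$ has poles only at singletons. Therefore
\[
\Psi^J_G-\Psi^A_G=N\Big/\prod_v\ell_{\{v\}},
\]
where $N$ is zero or a homogeneous polynomial of degree $n$.

Suppose that $G$ has a bridge $e=xy$. In both models, the differences of $U$ on either side and the parts of the path there are those of independent copies of the model on the two sides. In (J), the side that is $T$-even uses its part of $T$ toggled at the end of the bridge. The difference $U_y-U_x$ is independent of these, with density $\frac12\alpha_ee^{-\alpha_e|t|}$. Hence $N=0$ by induction.

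If $G$ has no bridge, let $\alpha_e\to0$. The weights on $e$ tend to infinity in probability, so in both models $\Psi_G$ tends to $\Psi_{G-e}$, or to zero if $\gamma$ uses $e$. By induction, every $\alpha_e$ divides $N$. Thus $N=0$ if $m>n$.

In the remaining case $G$ is a cycle and $N$ is a constant times $\prod_e\alpha_e$. It suffices to check $\beta=0$ and $a\ne b$. Let $\gamma,\tilde\gamma$ be the two paths from $a$ to $b$.

In (J), generate $T$ by giving the weights independent random signs, and let $Z,\tilde Z$ be the signed sums along the two paths. Up to a common constant, the two optima are $\min(0,Z+\tilde Z)$ and $\min(Z,\tilde Z)$. So $P_{ab}=\gamma$ exactly when $|Z|<|\tilde Z|$.

In (A), let $p_j,q_j$ be the forward and backward weights along $\gamma$. Put
\[
R=\max_k\Big[\sum_{j<k}(p_j-q_j)+p_k\Big],
\]
and define $\tilde R$ likewise. An arborescence omits one edge of the cycle, and comparing the choices shows that $P_{ab}=\gamma$ exactly when $R<\tilde R$. The sum $\sum_j(p_j-q_j)$ has the law of $Z$. At the first $k$ for which the bracket exceeds $t>0$, the excess is exponential with the rate of $q_k$. So, given $R>t$, the full sum is symmetric about $t$. Hence $\PP(R>t)=2\PP(Z>t)$, and $R$ has the law of $|Z|$. This completes the induction.

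(v) \emph{Gaussian bonds.} In each model, $\PP(P_{ab}=\gamma)$ is multilinear in the tail functions of the edges. It is continuous for the norm $\int_0^\infty t|\Phi''(t)|\,dt$, which bounds the $L^1$ norms of both $\Phi'(t)$ and $\Phi''(s+t)$. By uniqueness of Laplace transforms, the exponentials span a dense subspace of $L^1(t\,dt)$. The identity therefore extends to the Gaussian $\Phi$. \hfill$\square$

\medskip
{\it Exploring from Two Plaquettes---}
The branch of an arborescence is found by the Chu--Liu--Edmonds algorithm \cite{CLE}. We use the sequential form studied by Ray and Sen \cite{RS}. Keep a list of disjoint clusters of grid points, initially $\{u\}$. Subtract from all arcs leaving the last cluster their least weight, and follow the arc that becomes zero.
\begin{itemize}
\item If it leads to a new interior point, append that point as a new cluster.
\item If it leads to an earlier cluster, merge that cluster with all later ones.
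\item If it leads to the boundary, stop.
\end{itemize}
The \emph{trace} $K_u$ is the union of the edges followed.

Each subtraction shifts the weights of all arborescences of the contracted graph equally. Each merger contracts a cycle of zero weight, and the minimal arborescence is recovered from the contracted one by adding all but one arc of that cycle. At the end, the clusters lie on a path of zero weight to $\partial$, which belongs to the minimal arborescence of the contracted graph. Consequently, \emph{the branch from every visited point ends with the final arc of the exploration.}

From now on, explorations take place in $D=(-1,1)^2$. An \emph{obstacle} is a finite union $\Gamma\subset\overline D$ of horizontal and vertical dyadic segments such that $\Gamma\cup\partial D$ is connected. If $u\notin\Gamma$, the component $\Omega$ of $D\setminus\Gamma$ containing $u$ is a polygon. The exploration reads only arcs that start at visited points. So the explorations in $D$ and in $\Omega$ agree until they reach $\partial\Omega$, and Lemma 1 gives, for small $\delta$,
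\begin{equation}\label{local}
\PP(K_u\cap\Gamma=\emptyset)=\PP^\delta_{\Omega,u}(X\in\partial\Omega\setminus\Gamma).
\end{equation}

\noindent
\textbf{Lemma 2.} \emph{Let $K_u$ and $\tilde K_v$ be traces built from independent weights. For every $I\subset\partial D$,}
\[
\big|\PP^\delta_{D,u}(X\in I)-\PP^\delta_{D,v}(X\in I)\big|
\le\PP(K_u\cap\tilde K_v\cap D=\emptyset).
\]

\emph{Proof.} First run both explorations with the same weights. If they visit a common interior point, their final arcs coincide. By Lemma 1, the left side is thus at most the probability that their sets of visited interior points are disjoint.

Fix disjoint sets $V_1\ni u$ and $V_2\ni v$ of interior points. Run the $i$th exploration with the arcs from $V_i$ to other interior points removed. Let $y(x)$ be the total amount subtracted while $x\in V_i$ belongs to the last cluster. The true exploration visits exactly $V_i$ if and only if the restricted run visits all of $V_i$ and reaches the boundary, and each removed arc from $x$ has weight greater than $y(x)$.

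The two restricted runs use disjoint sets of edges, and they use none of the edges carrying removed arcs. Condition on both runs. An edge $xx'$ between $V_1$ and $V_2$ passes both tests with probability $\Phi(y(x)+y(x'))$, which is at most $\Phi(y(x))\Phi(y(x'))$ by (\ref{sub}). Every other edge is tested at most once. So the probability that the visited sets are $V_1$ and $V_2$ is at most its value for independent weights. Summing over $V_1,V_2$ proves the lemma. \hfill$\square$

\medskip
{\it Detecting Intersections---}
By (\ref{local}), the requirement (\ref{CI}) would make $K_u$ avoid obstacles with the same limiting probabilities as a Brownian path. This is the mechanism behind the universality of Brownian hulls found by Lawler and Werner \cite{LW}. It does not yet give what we need, because two lattice traces with overlapping limiting hulls might interleave without touching. We therefore show that intersections can be certified by avoidance events alone.

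Let $Q=x+[0,r]^2$ be a dyadic square, with $r=2^{-k}$ and $x\in r\mathbb Z^2$. Its \emph{horizontal trap} is the rectangle $x+[0,3r]\times[0,r]$. The \emph{rim} of the trap consists of its top, bottom and right sides. Its first and second \emph{gates} are the vertical cross-cuts at distances $r$ and $2r$ from the open left side. The \emph{vertical trap} is the mirror image in the diagonal of $Q$ through $x$. We use only squares whose two traps lie in $D$.

Let $K$ be a trace, or the range of a path stopped on $\partial D$, and let $\ext K$ be the unbounded component of its complement. We say that $K$ \emph{enters} a trap if the rim lies in $\ext K$ and $K$ meets the first gate. It \emph{enters deeply} if it also meets the second gate. The square $Q$ \emph{catches} $(K_1,K_2)$ if $K_1$ enters its horizontal trap and $K_2$ enters its vertical trap. In that case $K_1$ crosses $Q$ horizontally and $K_2$ crosses it vertically, so they meet in $Q$.

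Entering a trap with first gate $g$ is the countable union of the events
\begin{equation}\label{enter}
\{K\cap\Gamma=\emptyset\}\setminus\{K\cap(\Gamma\cup g)=\emptyset\},
\end{equation}
where $\Gamma$ runs over the obstacles that contain the rim.

\medskip\noindent
\textbf{Lemma 3.} \emph{Let $B_1,B_2$ be the ranges of independent Brownian motions from distinct points $u,v\in D$, stopped on $\partial D$. Almost surely, if they intersect, then some square catches them.}
\medskip

\emph{Proof.} Let $E$ be the event that they intersect but are not caught. Almost surely $B_1\cap B_2$ is a compact subset of $D\setminus\{u,v\}$. We show that on $E$ a local modification produces a catch at any small scale, and that these modifications have summable probabilities.

Work on $E$. For dyadic $r$, let $O$ be the unbounded component of the set of points at distance more than $100r$ from $B_1\cup B_2$. Since $B_1\cup B_2$ is connected, so is $\partial O$. It is covered by the two closed sets $\{\mathrm{dist}(\cdot,B_i)=100r\}$. Both meet $\partial O$, as one sees by moving outwards from the exit point of $B_i$. Hence some $y\in\partial O$ is at distance exactly $100r$ from both paths.

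Let $Q\ni y$ be a dyadic square of side $r$ and centre $c$, and let $\Delta$ be the closed disc of radius $10r$ about $c$. Let $x_i\in B_i$ be a point nearest to $y$, and choose $\xi_i\in r\mathbb Z^2$ within $r$ of $x_i$. Then
\begin{equation}\label{data}
98r\le|\xi_i-c|\le102r .
\end{equation}
As $r\to0$ the point $y$ approaches $B_1\cap B_2$. So for small $r$ the disc of radius $200r$ about $c$ lies in $D\setminus\{u,v\}$. Call $a=(Q,\xi_1,\xi_2)$ \emph{admissible} if it has this property and satisfies (\ref{data}).

For admissible $a$, let $W_i$ be the union of the closed disc of radius $4r$ about $\xi_i$ and a thin closed tube. The tube runs straight towards $c$ until it enters $\Delta$. It then stays in $\Delta$ and passes through the open side of the $i$th trap to beyond its second gate, without touching the rim or disconnecting $\Delta$. Up to scaling and translation there are finitely many $a$, so we fix these shapes once and for all.

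In the situation above, every point of $W_i$ outside the interior of $\Delta$ is within $100r$ of $x_i$, and so is not in $O$. The set $O$ contains a path from infinity to $\Delta$, and $\Delta$ misses $B_i$. Hence the $i$th rim lies in $\ext(B_i\cup W_i)$.

Let $E_a$ be the event that $E$ occurs and that, for $i=1,2$, the path $B_i$ comes within $r$ of $\xi_i$ and the $i$th rim lies in $\ext(B_i\cup W_i)$. We have shown that on $E$ infinitely many of the $E_a$ occur.

Fix $a$. Consider the piece of the $i$th path from its first visit to the circle of radius $r$ about $\xi_i$ until its next visit to the circle of radius $2r$. Replace it by a Brownian piece with the same endpoints, conditioned to do the following in order, while staying in $W_i$:
\begin{itemize}
\item meet the second gate;
\item close a loop around the disc of radius $2r$ about $\xi_i$;
\item return to the circle of radius $r$, and run until it next hits the circle of radius $2r$.
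\end{itemize}
By scaling, this detour has probability bounded below, uniformly in $a$ and in the starting point. The hitting density on the larger circle, from any point of the smaller one, lies between $1/3$ and $3$ times the uniform density. By the strong Markov property, the law of the modified pair $(B_1',B_2')$ on $E_a$ is therefore at most a constant $C$ times the law of $(B_1,B_2)$.

On $E_a$ we have $B_i'\subset B_i\cup W_i$, so both modified paths enter their traps at $Q$ deeply. The new loop surrounds the removed piece, so $\ext B_i'\subset\ext B_i$.

Suppose that both modified paths enter deeply the traps of a square $Q'$ of side $r'$. The rims of $Q'$ lie in the original exteriors, and $Q'$ does not catch the original pair. So for some $i$, the path $B_i$ misses the first gate and everything beyond it. The new piece starts on $B_i$ and avoids the rim, so it must meet both gates. Since $\mathrm{diam}\,W_i<120r$, it follows that $r'\le120r$ and that $Q'$ lies within $500r$ of $Q$.

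Let $G_a$ be the event that both paths enter their traps at $Q$ deeply, and that every square with this property has side at most $120r$ and lies within $500r$ of $Q$. We have proved $\PP(E_a)\le C\,\PP(G_a)$. If $G_a$ and $G_{a'}$ both occur, their squares have comparable sizes and lie within a bounded multiple of that size of each other. So only boundedly many $G_a$ occur at once, and $\sum_a\PP(E_a)<\infty$. By the Borel--Cantelli lemma, $\PP(E)=0$. \hfill$\square$

\medskip
{\it Testing Conformal Invariance---}
We can now prove Theorem 1. Take $u=(-\epsilon,0)$ and $v=(\epsilon,0)$ with $\epsilon$ dyadic. Let $I$ be the right half of $\partial D$, and put $h=\omega_D(\cdot,I)$. The harmonic function $h-\frac12$ is odd under reflection in the vertical axis and positive to its right. By the Hopf lemma, $h(v)-h(u)\ge c\epsilon$ for some $c>0$.

Lawler, Schramm and Werner \cite{LSW} proved that independent Brownian motions from $u$ and $v$, stopped on the unit circle, are disjoint with probability $\epsilon^{5/4+o(1)}$. Continuing them to $\partial D$ only lowers this probability. We may therefore fix $\epsilon$ so that
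\begin{equation}\label{gap}
\lambda:=h(v)-h(u)-\PP(B_1\cap B_2=\emptyset)>0 .
\end{equation}

By Lemma 3 and (\ref{enter}), there is an event $\mathcal E$ for a pair of paths with three properties. It depends only on which of finitely many obstacles each path avoids. It implies that the pair is caught. Its Brownian probability exceeds $\PP(B_1\cap B_2\ne\emptyset)-\lambda/2$.

A union of obstacles is an obstacle. By inclusion--exclusion and independence, the probability of $\mathcal E$ is thus a polynomial in finitely many avoidance probabilities. The polynomial is the same for $(B_1,B_2)$ and for $(K_u,\tilde K_v)$. If an obstacle contains the starting point, both avoidance probabilities vanish. Otherwise the lattice one is given by (\ref{local}), and the Brownian one is the harmonic measure of the same boundary set.

Let the list in Theorem 1 consist of these triples, together with $(D,u,I)$ and $(D,v,I)$. Choose $\eta<\lambda/8$ so small that changing each avoidance probability by less than $\eta$ changes the polynomial by less than $\lambda/4$. If all the discrepancies were below $\eta$ for some small $\delta$, Lemma 2 would give
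\begin{align*}
h(v)-h(u)-2\eta&\le1-\PP\big((K_u,\tilde K_v)\in\mathcal E\big)\\
&\le\PP(B_1\cap B_2=\emptyset)+3\lambda/4 .
\end{align*}
This contradicts (\ref{gap}), and Theorem 1 follows. \hfill$\square$

\medskip
{\it Consequences for SLE---}
Radial SLE$_\kappa$ between $z$ and a boundary point drawn from harmonic measure satisfies (\ref{CI}) for every $\kappa$. So does any other conformally invariant law for a curve from $z$ to the boundary. Theorem 1 excludes all of them as the limit of the DWs.

Chordal SLE can be excluded more directly. Surround $D$ by fixed spins, joined to their neighbours in $D$ by Gaussian bonds. For dyadic points $a,b$ on the bottom side, let $\gamma_{ab}$ be the wall created by reversing the fixed spins between them.

\medskip\noindent
\textbf{Theorem 2.} \emph{Let $0<\kappa<4$. There is no sequence $\delta\to0$ along which every $\gamma_{ab}$ converges in law, in the Hausdorff metric, to chordal SLE$_\kappa$ in $D$ from $a$ to $b$.}
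\medskip

\emph{Proof.} Suppose there is one. Let $[a,b]$ be the middle half of the bottom side, and divide it into $N=2^k$ equal intervals $[a_i,a_{i+1}]$. Reverse the fixed spins one interval at a time. Reversing a fixed spin amounts to reversing its bond, which preserves the law of the disorder. So the wall created at step $i$ has the law of $\gamma_{a_ia_{i+1}}$. The wall $\gamma_{ab}$ is the sum modulo two of these $N$ walls. If it enters the upper half of $D$, one of them does too.

For $\kappa<8$ and $R\ge3$, an SLE$_\kappa$ in the half-plane from $0$ to $x$ reaches distance $Rx$ with probability at most $CR^{1-8/\kappa}$ \cite[Corollary 1.2]{AK}. A conformal map from $D$ to the half-plane has bounded distortion near $[a,b]$. Letting $\delta\to0$ in the union bound, we find that SLE$_\kappa$ from $a$ to $b$ enters the open upper half of $D$ with probability at most $C'N^{2-8/\kappa}$. This tends to zero as $N\to\infty$. But the probability is positive, since the curve passes on either side of any interior point with positive probability \cite{Left}. \hfill$\square$

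\medskip
The relation $d_f=1+3/[4(3+\theta)]$ was obtained in Ref.~\cite{AHHM} by assuming SLE and an underlying conformal field theory. Theorems 1 and 2 do not determine the exponents, but they show that these assumptions cannot hold for all DWs. The value of $\theta$ from Ref.~\cite{KW} gives $1.2757$ on the right-hand side, which already lies outside the error bar on $d_f$.

The scope of the results should be kept in mind. Theorem 1 does not identify which polygon in the list is at fault. It does not exclude that short stretches of a wall resemble SLE, or that the wall is an SLE after conditioning on its endpoint. Nor does it settle the case simulated in Ref.~\cite{AHHM}, where both boundaries of the annulus are macroscopic. For annuli it shows only that CI cannot hold uniformly in the size of the hole.

We expect CI to fail for macroscopic holes too, for a heuristic reason. A wall is selected by comparing energies in different places, and a conformal map $f$ should rescale these by the non-constant factor $|f'|^{\theta}$. Similar reasoning has been applied to the minimal spanning tree \cite{CFN,GPS}, whose lack of CI was observed numerically by Wilson \cite{Wilson}. The proofs above use no assumption on $\theta$.

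\end{document}
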